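\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\hZ}{\widehat{\mathbb{Z}}}
\newcommand{\hF}{\widehat{F}_2}
\newcommand{\GT}{\widehat{\mathrm{GT}}}
\newcommand{\lD}{\mathsf{D}}
\newcommand{\ESC}{\mathsf{ESC}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\op}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\Dih}{\mathrm{Dih}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Ext}{\mathrm{Ext}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{The profinite pentagon equation and codimension one maps of little disks operads}
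\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the pentagon equation implies all other conditions in the definition of the profinite Grothendieck--Teichm\"uller group, which answers a question of Furusho. We also prove a topological analogue: for $n\geq 3$ every map from the little $(n-1)$-disks operad to the little $n$-disks operad extends to an automorphism of the latter in exactly two ways.
\end{abstract}

\maketitle

\section{Introduction}

The profinite Grothendieck--Teichm\"uller group $\GT$ was introduced by Drinfeld \cite{Dr}. It contains the absolute Galois group of $\Q$ \cite{Ih}, and it is the group of homotopy automorphisms of the profinite completion of the little $2$-disks operad $\lD_2$ \cite{Ho}.

Let $\hF$ be the free profinite group on $x,y$, let $\hF'$ be its closed commutator subgroup, and put $z=(xy)^{-1}$. An element of $\GT$ is a pair $(\lambda,f)$, with $\lambda=2\mu+1\in\hZ^\times$ and $f\in\hF'$, such that
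\begin{gather}
f(x,y)f(y,x)=1, \tag{I}\label{equ:I}\\
f(z,x)\,z^\mu f(y,z)\,y^\mu f(x,y)\,x^\mu=1, \tag{II}\label{equ:II}\\
f(x_{12},x_{23}x_{24})\,f(x_{13}x_{23},x_{34})
=f(x_{23},x_{34})\,f(x_{12}x_{13},x_{24}x_{34})\,f(x_{12},x_{23}), \tag{III}\label{equ:III}
\end{gather}
and such that $x\mapsto x^\lambda$, $y\mapsto f^{-1}y^\lambda f$ is an automorphism of $\hF$. The first two equations are the \emph{hexagon equations}. The third is the \emph{pentagon equation}, an identity in the profinite pure braid group on four strands.

For $f\in\hF'$ define $c(f)\in\hZ$ by $f\equiv(xyx^{-1}y^{-1})^{c(f)}$ modulo triple commutators. Furusho \cite{Fu} proved that the pentagon equation implies the hexagon equations in the pro-unipotent setting, and asked whether it does so in the profinite setting. Our main result is that it does.

\begin{thm}\label{thm:main}
Let $f\in\hF$ be any solution of \eqref{equ:III}. Then $f$ lies in $\hF'$ and satisfies \eqref{equ:I}, and there are exactly two $\mu\in\hZ$ for which \eqref{equ:II} holds. The two values of $\lambda=2\mu+1$ are opposite units with $\lambda^2=24c(f)+1$, and both pairs $(\lambda,f)$ belong to $\GT$.
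\end{thm}

In particular, the invertibility conditions in the definition of $\GT$ are automatic.

A solution of \eqref{equ:III} defines an operad map from $\lD_1$ to the profinite completion of $\lD_2$, and the hexagon equations say that this map extends to $\lD_2$. In this form the statement persists in all higher dimensions, without any completion. Mapping spaces of operads are always understood in the derived sense.

\begin{thm}\label{thm:higher}
Let $n\geq 3$. Every homotopy fiber of the restriction map
\[
\mathrm{Aut}(\lD_n)\to\Map(\lD_{n-1},\lD_n)
\]
is weakly equivalent to a set with two elements, which are exchanged by the reflection in $\R^{n-1}$. In particular, every map $\lD_{n-1}\to\lD_n$ is homotopic to the standard inclusion followed by an automorphism.
\end{thm}

We will derive both theorems from the idea underlying Willwacher's work on the extended Swiss Cheese operads \cite{W}. To an operad map $\varphi$ he associates, by pulling back along the forgetful maps, a colored operad $\ESC_\varphi$ in which some disks lie on the ``subspace'' $\varphi$ while the others move freely. He recovers operad maps from such objects through bimodules that are right torsors. We apply this to an \emph{unknown} map $\varphi$ of codimension one. We show that a free disk sees exactly two sides of the ``hyperplane'' $\varphi$, and that each side determines an extension of $\varphi$.

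The proof of Theorem \ref{thm:main} is elementary and self-contained. It uses only sections \ref{sec:basic}, \ref{sec:crossed}, \ref{sec:group} and \ref{sec:splitting}. The proof of Theorem \ref{thm:higher} relies on the results quoted in sections \ref{sec:centers} and \ref{sec:binomial}.

\subsection*{Remark about earlier work.}
Furusho's theorem has a second proof by Bar-Natan and Dancso \cite{BD}. Both proofs argue degree by degree in a Lie algebra, and thus only reach nilpotent quotients of $\hF$. The profinite question was tested by computer in finite quotients by Dolgushev, Le and Lorenz \cite{DLL}. A different simplification of the definition of $\GT$ is due to Hoshi, Minamide and Mochizuki \cite{HMM}. It starts from an automorphism of a configuration space group, which a solution of \eqref{equ:III} does not a priori provide.

Theorem \ref{thm:higher} is an integral and nonlinear form of the algebraic Cerf Lemma of Turchin and Willwacher \cite{TW}, which concerns deformation complexes in characteristic zero. The rationalized mapping spaces were computed in \cite{FTW}. To our knowledge, both of our theorems were open.

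Some further ideas are borrowed. The use of torsors goes back to \cite{CW}. Lemma \ref{lem:assoc} is an instance of the $2$-Segal condition \cite{DK}, and Proposition \ref{prop:splitting} is a profinite relative of Kan's theorem on cogroups \cite{Kan}. Tillmann and Weiss \cite{TiW} recover the complement of a submanifold of codimension at least three from the complements of its finite subsets. Section \ref{sec:complement} follows the same principle in codimension one.

\section{Notation and preliminaries}

\subsection{Basic notions}\label{sec:basic}
Groups act from the left. For elements $g,h$ of a profinite group, $f(g,h)$ denotes the image of $f\in\hF$ under $x\mapsto g$, $y\mapsto h$. If $f\in\hF'$, then $f(g,h)=1$ whenever $g$ and $h$ commute, and $f(g,h)$ does not change when $g$ or $h$ is multiplied by a central element.

Let $\sigma_i$ be the Artin generators of the braid group. The pure braid group $P_l$ is generated by the elements
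\[
x_{ij}=(\sigma_{j-1}\cdots\sigma_{i+1})\,\sigma_i^2\,(\sigma_{j-1}\cdots\sigma_{i+1})^{-1},\qquad 1\leq i<j\leq l,
\]
which form a basis of its abelianization. One has
\begin{equation}\label{equ:cables}
x_{12}x_{13}=\sigma_1\sigma_2^2\sigma_1,\qquad x_{13}x_{23}=\sigma_2\sigma_1^2\sigma_2,
\end{equation}
and $x_{12}x_{13}x_{23}$ is central in $P_3$.

Suppose that $f$ solves \eqref{equ:III} and that $f\equiv x^ay^b$ modulo $\hF'$. The exponents of $x_{12}$ and $x_{34}$ in \eqref{equ:III} give $a=2a$ and $b=2b$. Hence $f\in\hF'$.

\subsection{Crossed sets}\label{sec:crossed}
Let $T$ be a finite group. A \emph{crossed $T$-set} is a finite $T$-set $A$ with a degree map $|\cdot|\colon A\to T$ such that $|ta|=t|a|t^{-1}$. Crossed $T$-sets form a braided monoidal category \cite{FY}. The product is $A\times B$, with the diagonal action and $|(a,b)|=|a||b|$, and the braiding is
\[
A\times B\to B\times A,\qquad (a,b)\mapsto(|a|b,a).
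\]
Thus $P_l$ acts naturally on products of $l$ crossed sets, preserving the total degree. As these sets are finite, the action extends to the profinite completion.

For $g\in T$ let $T_g$ be the set $T$ with the action by left translation and the degree $|t|=tgt^{-1}$. Every element $a\in A$ of degree $g$ determines a morphism $T_g\to A$, $t\mapsto ta$. We put $E=T_1$.

\subsection{Right modules and centers}\label{sec:centers}
For Theorem \ref{thm:higher} we use the language of $\infty$-categories, and we put $m=n-1\geq2$. The little disks operads have a point in arity zero. Let $\op O$ be an operad equivalent to $\lD_n$. For a finite set $J$, the fiber of $\op O(J\sqcup\{0\})\to\op O(J)$ is $\R^n$ minus $|J|$ points, a wedge of $m$-spheres. Its $m$-th integral cohomology has as a basis the restrictions of the classes $\omega_{0j}$, $j\in J$, pulled back from a fixed generator of $H^m(\op O(2))$.

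Let $\op C$ be the $\infty$-category of right $\op O$-modules, that is, of presheaves of spaces on the symmetric monoidal envelope of $\op O$, with the Day convolution product. We write $\B\in\op C$ for $\op O$ regarded as a right module, and $\B^J$ for its tensor powers. Then $\Map(\B^K,X)=X(K)$, and
\begin{equation}\label{equ:envelope}
\B^J(K)=\coprod_{u\colon K\to J}\ \prod_{j\in J}\op O(u^{-1}(j)).
\end{equation}
So the endomorphism operad of $\B$ is $\op O$, and an action of an operad $\op P$ on $\B$ is the same as a map $\op P\to\op O$. This is the form in which we use the torsor principle of \cite{W}.

We need the following three results.

\begin{thm}[{\cite[Section 5.5.2]{HA}, \cite{AF}}]\label{thm:U}
Let $A$ be a $\lD_m$-algebra in $\op C$. The associative algebra $U=\int_{S^{m-1}\times\R}A$ has underlying object $\colim_V A^{\otimes\pi_0V}$, where $V$ runs through the $\infty$-category of finite disjoint unions of disks embedded in $S^{m-1}\times\R$. This $\infty$-category is sifted, and $\colim_V\pi_0V\simeq S^{m-1}$.
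\end{thm}

\begin{thm}[{\cite[Section 5.3.1]{HA}, \cite[Section 3]{Fr}}]\label{thm:center}
The algebra $A$ has a center $Z$. This is a $\lD_{m+1}$-algebra, determined by a universal property, with a map of $\lD_m$-algebras $Z\to A$. Naturally in $X\in\op C$,
\[
\Map(X,Z)\simeq\Map_U(A\otimes X,A).
\]
The unit of $Z$ corresponds to the identity of $A$, and $Z\to A$ corresponds to restriction along the unit of $A$.
\end{thm}

\begin{thm}[\cite{HKK}]\label{thm:HKK}
Every operad map $\lD_n\to\lD_n$ is an equivalence.
\end{thm}

\subsection{Integral homotopy theory}\label{sec:binomial}
A \emph{binomial ring} is a torsion-free commutative ring that is closed under the operations $a\mapsto\binom aj$. In such a ring $a^\ell\equiv a$ modulo $\ell$, for every prime $\ell$. Derived binomial rings will be our integral substitute for Sullivan's forms.

\begin{thm}[{\cite{KSZ}, see also \cite{An,HoB}}]\label{thm:binomial}
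Derived binomial rings form a presentable $\infty$-category. It has a conservative functor to $E_\infty$-algebras over $\Z$ that preserves limits and colimits. The objects whose underlying complex is a free abelian group in degree zero are ordinary binomial rings, with their ordinary morphisms. For a space $Y$ put $C^*(Y)=\lim_Y\Z$. If $Y$ is simply connected and of finite type, then $Y\to\Map(C^*(Y),\Z)$ is an equivalence.
\end{thm}

In particular, sifted colimits are computed on underlying complexes. The last assertion also holds for a disjoint union $Y_+\sqcup Y_-$ of two such spaces. Indeed, $\Map(\Z^2,\Z)$ consists of two points, and the pushouts of $\Z^2\to C^*(Y_+)\times C^*(Y_-)$ along them are $C^*(Y_+)$ and $C^*(Y_-)$.

\begin{lemma}\label{lem:ranktwo}
A binomial ring that is additively free of rank two is isomorphic to $\Z\times\Z$.
\end{lemma}
\begin{proof}
The ring is $\Z[t]$ modulo a monic quadratic polynomial. It is reduced modulo every prime, so the discriminant is $\pm1$. A discriminant is $0$ or $1$ modulo $4$, so it equals $1$. Hence the roots are consecutive integers.
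\end{proof}

\section{A group associated to a solution of the pentagon equation}\label{sec:group}

Fix a solution $f$ of \eqref{equ:III} and a finite group $T$. In this section we construct a group $\wt T$ of order $|T|^2$.

The guiding picture is the part of the extended Swiss Cheese operad of $f$ with a single free disk. The elements of $\wt T$ are the $T$-coverings of the plane minus one point of the real line, trivialized to the left and to the right of that point. Two points on the line give the product, and three points give its associativity. The free disk is the strand labelled $E$ below. The proofs do not depend on this picture.

\subsection{The pentagon equation with one free strand}
Let $\Phi_{A,B,C}$ be the action of $f(x_{12},x_{23})$ on a product $A\times B\times C$ of crossed $T$-sets. By \eqref{equ:cables}, the products of two generators appearing in \eqref{equ:III} act as double braidings of one factor with the product of two others. Hence \eqref{equ:III} gives
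\begin{equation}\label{equ:pent}
\Phi_{A,B,C\times D}\circ\Phi_{A\times B,C,D}
=(1\times\Phi_{B,C,D})\circ\Phi_{A,B\times C,D}\circ(\Phi_{A,B,C}\times1).
\end{equation}
For $g,h\in T$ put
\[
\alpha(g,h)=f(g,(gh)^{-1}),\qquad \beta(g,h)=f(g,h),\qquad \gamma(g,h)=f((gh)^{-1},h).
\]
These functions commute with simultaneous conjugation, and they equal $1$ on commuting pairs.

\begin{lemma}\label{lem:free}
Let $a,b$ be elements of crossed sets, of degrees $g,h$, and let $e\in E$. Then
\[
\Phi(e,a,b)=(\alpha(g,h)e,a,b),\quad
\Phi(a,e,b)=(a,\beta(g,h)e,b),\quad
\Phi(a,b,e)=(a,b,\gamma(g,h)e).
\]
\end{lemma}
\begin{proof}
The double braiding of $E$ with a crossed set, in either order, multiplies $e$ by the degree of the other entry and fixes that entry. This proves the second formula. Since $x_{12}x_{13}x_{23}$ is central and $f\in\hF'$, we have
\[
f(x_{12},x_{23})=f(x_{12},(x_{12}x_{13})^{-1})=f((x_{13}x_{23})^{-1},x_{23}).
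\]
On $(e,a,b)$ the braids $x_{12}$ and $x_{12}x_{13}$ multiply $e$ by $g$ and by $gh$. On $(a,b,e)$ the braids $x_{13}x_{23}$ and $x_{23}$ multiply $e$ by $gh$ and by $h$. The other two formulas follow.
\end{proof}

\begin{lemma}\label{lem:four}
For $g,h,k\in T$ there are $p,q,r\in T$ such that $g'=pgp^{-1}$, $h'=qhq^{-1}$ and $k'=rkr^{-1}$ satisfy $g'h'k'=ghk$ and
\begin{align}
\alpha(g',h'k')\,p&=\alpha(gh,k)\,\alpha(g,h),\label{equ:P0}\\
\beta(g',h'k')\,p&=\alpha(h',k')\,q\,\beta(g,h),\label{equ:P1}\\
r\,\beta(gh,k)&=\beta(h',k')\,q\,\gamma(g,h),\label{equ:P2}\\
r\,\gamma(gh,k)&=\gamma(h',k')\,\gamma(g',h'k').\label{equ:P3}
\end{align}
\end{lemma}
\begin{proof}
Define $(p,q,r)=\Phi(1,1,1)\in T_g\times T_h\times T_k$. The total degree is preserved, so $g'h'k'=ghk$. By naturality, $\Phi(a,b,c)=(pa,qb,rc)$ for all elements $a,b,c$ of degrees $g,h,k$ in arbitrary crossed sets. This applies also when one of $a,b,c$ is replaced by its pair with $e\in E$, which has the same degree.

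Now evaluate \eqref{equ:pent} on $(e,a,b,c)$, $(a,e,b,c)$, $(a,b,e,c)$ and $(a,b,c,e)$, using Lemma \ref{lem:free}. Comparing the entries in $E$ gives the four equations, in this order. For example, on $(a,e,b,c)$ the two maps on the left multiply $e$ first by $p$ and then by $\beta(g',h'k')$. The three maps on the right multiply it by $\beta(g,h)$, then by $q$, then by $\alpha(h',k')$.
\end{proof}

\subsection{A multivalued product}
\begin{defi}
Let $\wt T$ be the quotient of $T^3$ by the action $t(e,g,e')=(te,tgt^{-1},te')$. We write $[e,g,e']$ for its elements. A \emph{triangle} is an orbit of tuples $(g,h;e_0,e_1,e_2)\in T^5$, where $T$ conjugates $g,h$ and translates the $e_i$. Its first, second and third sides are
\[
[e_0,g,e_1],\qquad[\beta(g,h)e_1,\,h,\,\gamma(g,h)e_2],\qquad[\alpha(g,h)e_0,\,gh,\,e_2].
\]
We write $w\in u*v$ if there is a triangle with sides $u,v,w$, in this order.
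\end{defi}

Both actions are free. So $\wt T$ has $|T|^2$ elements, and there are $|T|^4$ triangles.

\begin{lemma}\label{lem:assoc}
If $\xi\in u*v$ and $\eta\in\xi*w$, then there is $\xi'\in v*w$ with $\eta\in u*\xi'$.
\end{lemma}
\begin{proof}
Represent the first triangle by $(g,h;e_0,e_1,e_2)$. The second one then has a representative of the form $(gh,k;\alpha(g,h)e_0,e_2,e_3)$. Thus
\begin{align*}
u&=[e_0,g,e_1], & v&=[\beta(g,h)e_1,\,h,\,\gamma(g,h)e_2],\\
w&=[\beta(gh,k)e_2,\,k,\,\gamma(gh,k)e_3], & \eta&=[\alpha(gh,k)\alpha(g,h)e_0,\,ghk,\,e_3].
\end{align*}
With the notation of Lemma \ref{lem:four}, consider the triangle
\[
\bigl(h',k';\ q\beta(g,h)e_1,\ q\gamma(g,h)e_2,\ \gamma(g',h'k')e_3\bigr).
\]
Its first side is $v$, with the representative moved by $q$. By \eqref{equ:P2} and \eqref{equ:P3} its second side is $w$, with the representative moved by $r$. By \eqref{equ:P1} its third side is
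\[
\xi'=[\beta(g',h'k')pe_1,\ h'k',\ \gamma(g',h'k')e_3].
\]
The triangle $(g',h'k';pe_0,pe_1,e_3)$ has first side $u$ and second side $\xi'$. By \eqref{equ:P0} its third side is $\eta$.
\end{proof}

\subsection{The group $\wt T$}
\begin{prop}\label{prop:group}
For all $v,w\in\wt T$ there is exactly one triangle with first side $v$ and second side $w$. Taking its third side as the product $vw$ makes $\wt T$ a group, functorially in $T$.
\end{prop}
\begin{proof}
If $g$ and $h$ commute, then by definition
\begin{equation}\label{equ:commuting}
[e_0,gh,e_2]\in[e_0,g,e_1]*[e_1,h,e_2].
\end{equation}
Put $\mathbf 1=[e,1,e]$, which does not depend on $e$. For $v=[e,h,e']$ put $\bar v=[e',h^{-1},e]$. By \eqref{equ:commuting} we have $\mathbf 1\in\bar v*v$ and $w\in\mathbf 1*w$. Lemma \ref{lem:assoc} then shows that $v*w$ is not empty.

So the map sending a triangle to its first two sides is surjective. It is a map between sets with $|T|^4$ elements, and is therefore bijective. The resulting product is associative by Lemma \ref{lem:assoc}. It has the left unit $\mathbf 1$ and left inverses $\bar v$, so it is a group law. Homomorphisms commute with $\alpha,\beta,\gamma$, which gives functoriality.
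\end{proof}

\begin{cor}\label{cor:invertible}
The endomorphism $x\mapsto x$, $y\mapsto f^{-1}yf$ of $\hF$ is an automorphism.
\end{cor}
\begin{proof}
The triangle $(g,h;e_0,1,e_2)$ has first side $[e_0,g,1]$ and second side $[1,\beta^{-1}h\beta,\beta^{-1}\gamma e_2]$, where $\beta,\gamma$ are evaluated at $(g,h)$. By Proposition \ref{prop:group}, the map $(g,h)\mapsto(g,f(g,h)^{-1}hf(g,h))$ on $T^2$ is surjective, hence bijective. So the endomorphism induces a bijection of $\mathrm{Hom}(\hF,T)$ for every finite group $T$.
\end{proof}

Define natural maps $\Delta,\kappa\colon T\to\wt T$ by $\Delta(t)=[1,1,t]$ and $\kappa(g)=[1,g,1]$. Formula \eqref{equ:commuting} gives $\Delta(s)[e,g,e']\Delta(t)=[es^{-1},g,e't]$. From this and \eqref{equ:commuting} we read off the following properties.
\begin{enumerate}
\item[(D1)] Every element of $\wt T$ is uniquely of the form $\kappa(g)\Delta(t)$.
\item[(D2)] The map $\Delta$ is a homomorphism, and $\Delta(t)\kappa(g)\Delta(t)^{-1}=\kappa(tgt^{-1})$.
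\item[(D3)] If $g$ and $h$ commute, then $\kappa(gh)=\kappa(g)\kappa(h)$.
\end{enumerate}
By (D1), a subgroup $T'\subset T$ gives a subgroup $\wt{T'}\subset\wt T$.

\section{The structure of the group $\wt T$}\label{sec:splitting}

We now show that $\wt T$ is naturally isomorphic to $T\times T$, and deduce Theorem \ref{thm:main}. The two factors are the two sides of the line.

\subsection{The splitting}
For $\mu\in\hZ$ define a natural map of sets
\[
\pi_\mu\colon\wt T\to T,\qquad\pi_\mu(\kappa(g)\Delta(t))=g^{-\mu}t .
\]

\begin{prop}\label{prop:splitting}
There are exactly two $\mu\in\hZ$ such that $\pi_\mu$ is a homomorphism for every finite group $T$. Their difference is a unit of $\hZ$.
\end{prop}

\begin{proof}
We only use functoriality and (D1)--(D3). By an involution we mean an element $s$ with $s^2=1$. For such an element put
\[
s^+=\kappa(s)\Delta(s),\qquad s^-=\kappa(s).
\]
These are commuting involutions with product $\Delta(s)$. The maps $s\mapsto s^\pm$ are injective, and
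\begin{equation}\label{equ:conj}
\Delta(g)\,s^\pm\,\Delta(g)^{-1}=(gsg^{-1})^\pm .
\end{equation}
If $s$ and $t$ are commuting involutions, then $s^+,s^-,t^+,t^-$ all commute, and $(st)^\pm=s^\pm t^\pm$.

\smallskip
\emph{Step 1: the symmetric group $S_3$.}
Let $c$ be a $3$-cycle and $s$ a transposition. The subgroup $V=\wt{\langle c\rangle}$ of $\wt{S_3}$ is the kernel of the map induced by the sign, so it is normal. It is an $\mathbb F_3$-vector space with basis $\kappa(c),\Delta(c)$, and conjugation by $\Delta(s)$ inverts it.

Decompose $V$ into eigenspaces of $s^+$, and write accordingly $\Delta(c)=c^+c^-$, where $s^+$ inverts $c^+$ and fixes $c^-$. Then $s^-=s^+\Delta(s)$ fixes $c^+$ and inverts $c^-$. Hence $c\mapsto c^\pm$, $s\mapsto s^\pm$ defines two homomorphisms $\rho^\pm\colon S_3\to\wt{S_3}$. Their images commute, and $\rho^+(g)\rho^-(g)=\Delta(g)$. By \eqref{equ:conj} it follows that $\rho^\pm(t)=t^\pm$ for every transposition $t$. So for any two transpositions $s,t\in S_3$,
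\begin{equation}\label{equ:coxeter}
s^+t^-=t^-s^+,\qquad(s^+t^+)^3=(s^-t^-)^3=1 .
\end{equation}

\smallskip
\emph{Step 2: the symmetric group $S_N$, $N\geq5$.}
Two Coxeter generators $s_i,s_j$ either commute or generate a copy of $S_3$. By \eqref{equ:coxeter} and the Coxeter presentation, $s_i\mapsto s_i^\pm$ defines two homomorphisms $\rho^\pm\colon S_N\to\wt{S_N}$ with commuting images. Again $\rho^+(g)\rho^-(g)=\Delta(g)$, since this holds on generators. By \eqref{equ:conj} we have $\rho^\pm(s)=s^\pm$ for all transpositions. The same then holds for all involutions, which are products of commuting transpositions.

Consider the homomorphism
\[
\rho\colon S_N\times S_N\to\wt{S_N},\qquad\rho(g,h)=\rho^+(g)\rho^-(h).
\]
A nontrivial normal subgroup of $S_N\times S_N$ contains the alternating group of one of the factors. If $\rho$ had a nontrivial kernel, then $s^+$ or $s^-$ would thus be the same for all transpositions $s$, which is not the case. So $\rho$ is injective. Both groups have order $N!^2$, and hence $\rho$ is an isomorphism.

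Let $\pi^\pm\colon\wt{S_N}\to S_N$ be the two components of $\rho^{-1}$. They satisfy $\pi^\pm\circ\Delta=\mathrm{id}$, and for all involutions $s$,
\begin{equation}\label{equ:values}
\pi^\pm(s^\pm)=s,\qquad\pi^\pm(s^\mp)=1 .
\end{equation}

\smallskip
\emph{Step 3: dihedral groups.}
For $d\geq1$ embed $\Dih_d=\langle s,t\mid s^2=t^2=(st)^d=1\rangle$ in some $S_N$. The group $\rho(\Dih_d\times\Dih_d)$ is generated by $s^\pm,t^\pm$, so it lies in $\wt{\Dih_d}$. By counting, the two groups are equal. Hence $\wt{\Dih_d}$ is generated by $s^\pm,t^\pm$, and we obtain homomorphisms $\pi^\pm\colon\wt{\Dih_d}\to\Dih_d$ satisfying \eqref{equ:values}. Checking on generators, we see that the maps $\pi^\pm$ are natural for all homomorphisms $\Dih_d\to\Dih_{d'}$ and $\Dih_d\to S_N$.

Naturality for the quotient map $\Dih_d\to\Dih_1$ shows that $\pi^\pm(\kappa(st))$ is a power of $st$. Naturality for the quotient maps $\Dih_d\to\Dih_{d'}$, $d'\mid d$, shows that the exponents are compatible. So there are $\mu_\pm\in\hZ$ with
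\[
\pi^\pm(\kappa(st))=(st)^{-\mu_\pm}\qquad\text{in every }\Dih_d .
\]

\smallskip
\emph{Step 4: all finite groups.}
Every permutation is a product of two involutions, and hence the image of $st$ under a homomorphism from some $\Dih_d$. Therefore $\pi^\pm(\kappa(g))=g^{-\mu_\pm}$ for all $g\in S_N$. This means that $\pi^\pm=\pi_{\mu_\pm}$ on $\wt{S_N}$.

Every finite group $T$ embeds in some $S_N$. So $(\pi_{\mu_+},\pi_{\mu_-})\colon\wt T\to T\times T$ is an injective homomorphism for all $T$. For $T=\Z/\ell$ with $\ell$ prime, injectivity says that $\mu_+\not\equiv\mu_-$ modulo $\ell$. Thus $\mu_+-\mu_-$ is a unit.

Finally, suppose that $\pi_\mu$ is a homomorphism for all $T$. On the generators of $\wt{\Dih_d}$ it agrees with $\pi^+$ if $\mu$ is even, and with $\pi^-$ if $\mu$ is odd. Evaluating on $\kappa(st)$ for all $d$ gives $\mu=\mu_+$ or $\mu=\mu_-$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
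We saw in section \ref{sec:basic} that $f\in\hF'$. Since $\pi_\mu[e,g,e']=e^{-1}g^{-\mu}e'$, the map $\pi_\mu$ is a homomorphism on $\wt T$ if and only if
\[
g^{-\mu}\,\beta(g,h)^{-1}\,h^{-\mu}\,\gamma(g,h)=\alpha(g,h)^{-1}(gh)^{-\mu}\qquad\text{for all }g,h\in T.
\]
Put $\bar f(x,y)=f(y,x)^{-1}$. The above condition holds for all finite $T$ if and only if
\begin{equation}\tag{$H_\mu$}
\bar f(z,x)\,z^\mu\,\bar f(y,z)\,y^\mu\,f(x,y)\,x^\mu=1\qquad\text{in }\hF .
\end{equation}
By Proposition \ref{prop:splitting}, $(H_\mu)$ holds for exactly two values $\mu_+,\mu_-$, whose difference is a unit.

Reduce $(H_\mu)$ modulo triple commutators, and put $\zeta=xyx^{-1}y^{-1}$. Each of the three factors involving $f$ becomes $\zeta^{c(f)}$, while $z^\mu y^\mu x^\mu=\zeta^{-\mu(\mu+1)/2}$. Hence
\begin{equation}\label{equ:quadratic}
\mu_\pm(\mu_\pm+1)=6c(f).
\end{equation}
Subtracting gives $(\mu_+-\mu_-)(\mu_++\mu_-+1)=0$, so that $\mu_++\mu_-=-1$. Therefore $\lambda_\pm=2\mu_\pm+1=\pm(\mu_+-\mu_-)$ are opposite units. By \eqref{equ:quadratic} their square is $24c(f)+1$.

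Next we derive \eqref{equ:I}. Let $\mu=\mu_+$. In $(H_{-1-\mu})$ replace $(x,y,z)$ by $(y,x,z')$, where $z'=(yx)^{-1}=yzy^{-1}=x^{-1}zx$. This gives
\[
y\,\bar f(z,y)\,z^{-1-\mu}\,y^{-1}\cdot x^{-1}\bar f(x,z)\,x\cdot x^{-1-\mu}f(y,x)\,y^{-1-\mu}=1 .
\]
Since $y^{-1}x^{-1}=z$, this says that $\bar f(z,y)z^{-\mu}\bar f(x,z)x^{-\mu}f(y,x)y^{-\mu}=1$. Taking inverses, we find
\[
y^\mu\,\bar f(x,y)\,x^\mu f(z,x)\,z^\mu f(y,z)=1 .
\]
Replace $(x,y,z)$ by $(y,z,x)$ and move the last factor to the front. The result is
\[
f(z,x)\,z^\mu\,\bar f(y,z)\,y^\mu f(x,y)\,x^\mu=1 .
\]
Comparison with $(H_\mu)$ shows that $f(z,x)=\bar f(z,x)$. As $z,x$ are free generators, $f=\bar f$, which is \eqref{equ:I}.

Given \eqref{equ:I}, equation \eqref{equ:II} is the same as $(H_\mu)$, so it holds exactly for $\mu=\mu_\pm$. Finally, $x\mapsto x^\lambda$, $y\mapsto y^\lambda$ is an automorphism of $\hF$ for every unit $\lambda$. Composing it with the automorphism of Corollary \ref{cor:invertible} shows that $(\lambda_\pm,f)\in\GT$.
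\hfill\qed

\begin{rem}
To obtain the hexagon equations in a finite group $T$, we used the pentagon equation for a symmetric group containing $T$. So we make no claim about the implication within one fixed finite quotient of $P_4$, which is the property tested in \cite{DLL}.
\end{rem}

\section{Recovering the operad map in higher dimensions}\label{sec:higher}

We return to the notation of section \ref{sec:centers}. A map $\varphi\colon\lD_m\to\op O$ makes $\B$ a $\lD_m$-algebra. Let $U$ and $Z$ be as in Theorems \ref{thm:U} and \ref{thm:center} for this algebra, so that
\[
Z(K)=\Map_U(\B\otimes\B^K,\B).
\]
Evaluation at $\emptyset$ is a symmetric monoidal functor from $\op C$ to spaces, and its right adjoint forms constant presheaves. So the map from $Z$ to the constant presheaf $Z(\emptyset)$ is a map of $\lD_n$-algebras. Let $\bar Z$ be its fiber over the unit. This is a $\lD_n$-algebra with $\bar Z(\emptyset)\simeq *$, equipped with a map of $\lD_m$-algebras $\bar Z\to\B$.

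One may think of $\bar Z(K)$ as the space of configurations of $K$ free disks that avoid all disks on the hyperplane at once. The following separation statement is shown in section \ref{sec:complement}.

\begin{prop}\label{prop:twosides}
For every $\varphi$, the right module $\bar Z$ is equivalent to $\B\otimes\B$.
\end{prop}

\subsection{The proof of Theorem \ref{thm:higher}}
Let $\Ext(\varphi)$ be the space of operad maps $\lD_n\to\op O$ under $\lD_m$. By Theorem \ref{thm:HKK}, for $\op O=\lD_n$ this is the homotopy fiber in question.

Let $\Sigma$ be the value of $\bar Z$ on a one-element set. By Proposition \ref{prop:twosides} it consists of two points. There is an equivalence $\bar Z\simeq\B^\Sigma$ inducing the identity on $\Sigma$, and it is unique up to contractible choice because $\op O(1)\simeq*$.

By \eqref{equ:envelope}, an $l$-ary operation on $\B^\Sigma$ lies over a map $u\colon\{1,\dots,l\}\times\Sigma\to\Sigma$. An operation of $\lD_n$ becomes homotopic to the identity when all inputs but one are filled with the unit. For such an operation $u$ must therefore be the projection. The operations over the projections form the product operad $\op O^\Sigma$. So the $\lD_n$-action on $\bar Z$ amounts to two operad maps
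\[
\psi_\epsilon\colon\lD_n\to\op O,\qquad\epsilon\in\Sigma .
\]
The inclusion of the factor $\epsilon$, followed by $\bar Z\to\B$, is a map of $\lD_m$-algebras from $(\B,\psi_\epsilon|_{\lD_m})$ to $(\B,\varphi)$. It is an equivalence, again because $\op O(1)\simeq*$. We have thus constructed a map
\[
\Sigma\to\Ext(\varphi).
\]

All steps are natural with respect to equivalences of pairs $(\op O,\varphi)$. So this map is equivariant for the group $G$ of automorphisms of $\op O$ under $\lD_m$. By Theorem \ref{thm:HKK} every point of $\Ext(\varphi)$ is an equivalence, and hence the orbit map $G\to\Ext(\varphi)$ through $\psi_\epsilon$ is an equivalence. By equivariance it factors through $\Sigma$. It follows that $\Ext(\varphi)$ is a nonempty homotopy retract of a set with two elements.

The reflection in $\R^m$ is an automorphism of $\lD_n$ under $\lD_m$, and has degree $-1$ on $\lD_n(2)\simeq S^{n-1}$. Precomposing $\psi_\epsilon$ with it therefore gives a second component of $\Ext(\varphi)$.
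\hfill\qed

\subsection{The Cerf Lemma for embedding calculus}
Write $\overline{\mathrm{Emb}}_\partial(D^j,D^n)$ for the space of embeddings modulo immersions, fixed near the boundary. For all $j\leq n$ the limit of its Goodwillie--Weiss tower is $\Omega^{j+1}\Map(\lD_j,\lD_n)$, based at the standard inclusion \cite{DT}. Theorems \ref{thm:higher} and \ref{thm:HKK} thus give the following.

\begin{cor}
For $n\geq3$ one has $T_\infty\overline{\mathrm{Emb}}_\partial(D^n,D^n)\simeq\Omega\,T_\infty\overline{\mathrm{Emb}}_\partial(D^{n-1},D^n)$.
\end{cor}

\section{The complement of an operadic hyperplane}\label{sec:complement}

It remains to show Proposition \ref{prop:twosides}. We add one free disk at a time, and determine the space of its positions by means of integral cochains.

\subsection{The positions of one free disk}
Let $\op M$ be the $\infty$-category of left $U$-modules $X$ in $\op C$ equipped with a module map $X\to\B$. For $X\in\op M$ let $W(X)$ be the fiber, over this map, of the restriction along the unit of $\B$,
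\[
\Map_U(X\otimes\B,\B)\to\Map_U(X,\B).
\]
The functor $W$ sends colimits to limits. We need two cases.
\begin{itemize}
\item If $X=U\otimes\B^J$, then $W(X)$ is a fiber of $\op O(J\sqcup\{0\})\to\op O(J)$.
\item If $X=\B\otimes\B^K$, with the map to $\B$ given by a point of $\bar Z(K)$, then $W(X)$ is the fiber of $\bar Z(K\sqcup\{0\})\to\bar Z(K)$ over that point.
\end{itemize}

Let $\op F\subset\op M$ be the full subcategory of objects of the first kind. The functors $\Map_U(U\otimes\B^J,X)=X(J)$ preserve colimits and jointly detect equivalences. Hence $\op M$ is the $\infty$-category of presheaves on $\op F$ \cite[Section 5.1.6]{HTT}. The functor $X\mapsto C^*(W(X))$ on $\op F$ thus extends uniquely to a colimit preserving functor $R$ from $\op M$ to derived binomial rings. There is a natural equivalence
\begin{equation}\label{equ:points}
W(X)\simeq\Map(R(X),\Z),\qquad X\in\op M .
\end{equation}
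Indeed, both sides send colimits to limits. They agree on $\op F$ by Theorem \ref{thm:binomial}, since $m\geq2$.

\subsection{Cohomology}
\begin{lemma}\label{lem:cohomology}
Let $X=\B\otimes\B^K$ be as above. The cohomology of $R(X)$ is free of rank two in degree $0$, free of rank $|K|$ in degree $m$, and zero otherwise. The map $\B\to X$ induces an isomorphism on $H^0R$, and the map $U\otimes\B^K\to X$ induces an isomorphism on $H^mR$.
\end{lemma}
\begin{proof}
Let $\op N\subset\op M$ be the closure of $\op F$ under sifted colimits. A functor on $\op N$ that preserves sifted colimits is determined by its restriction to $\op F$ \cite[Section 5.3.6]{HTT}. The object $\B\otimes\B^K$ lies in $\op N$, by the bar resolution of the $U$-module $\B$ and Theorem \ref{thm:U}. Sifted $\infty$-categories are weakly contractible, so $X(\emptyset)\simeq*$ for all $X\in\op N$. Hence there is a natural module map $U\to X$.

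Let $\tau$ be the colimit preserving functor from $\op C$ to spaces with $\tau(\B^J)=J$. Theorem \ref{thm:U} gives $\tau(U\otimes\B^J)\simeq S^{m-1}\sqcup J$. We claim that there is a natural equivalence of complexes
\begin{equation}\label{equ:duality}
\mathrm{cone}(\Z\to R(X))\simeq C_{m-*}(\tau X,\tau U),\qquad X\in\op N,
\end{equation}
where the relative chains are those of the map $\tau U\to\tau X$.

Both sides preserve sifted colimits. On $U\otimes\B^J$ both have cohomology $\Z^J$, concentrated in degree $m$, and we match $\omega_{0j}$ with $j$. A functor with values in complexes whose cohomology lies in one fixed degree is determined by that cohomology. So it suffices to check that this matching is natural.

A morphism $U\otimes\B^J\to U\otimes\B^{J'}$ is a point of $\colim_V\B^{\pi_0V\sqcup J'}(J)$. By \eqref{equ:envelope} it comes, up to homotopy, from a map $u\colon J\to\pi_0V\sqcup J'$ together with operations of $\op O$. On the right of \eqref{equ:duality} it sends $j$ to $u(j)$ if $u(j)\in J'$, and to zero otherwise.

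On the left it acts through a map $\op O(J'\sqcup\{0\})\to\op O(J\sqcup\{0\})$. This map inserts fixed operations into the inputs $J'$. It then inserts the result into a fixed operation whose other inputs are $u^{-1}(\pi_0V)$. So it pulls $\omega_{0j}$ back to $\omega_{0u(j)}$ if $u(j)\in J'$, and to zero otherwise. This proves \eqref{equ:duality}.

For $X=\B\otimes\B^K$ we have $\tau X=\{*\}\sqcup K$, and $\tau U=S^{m-1}$ maps to $*$. The relative homology is $\Z$ in degree $m$, coming from $\B$, and $\Z^K$ in degree $0$, coming from $U\otimes\B^K$. The lemma follows from the long exact sequence of the cone.
\end{proof}

\subsection{Proof of Proposition \ref{prop:twosides}}
By Lemma \ref{lem:cohomology} with $K=\emptyset$, the algebra $R(\B)$ is an ordinary binomial ring, free of rank two. By Lemma \ref{lem:ranktwo} it is $\Z\times\Z$. By \eqref{equ:points} the space $\bar Z(\{0\})=W(\B)$ therefore consists of two points, and $R(\B)\simeq C^*(W(\B))$.

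Regard the two points as maps $\B\to\bar Z$, and multiply them with a binary operation of $\lD_n$. We obtain a map of right modules
\[
\theta\colon\B\otimes\B\to\bar Z .
\]
By unitality it is an equivalence in arities $0$ and $1$. Suppose that it is an equivalence at the finite set $K$. To show that it is one at $K\sqcup\{0\}$, we compare the fibers over a point of $(\B\otimes\B)(K)$. Such a point lies over a decomposition $K=K_+\sqcup K_-$, and the map of fibers has the form
\[
Y=(\R^n\setminus K_+)\sqcup(\R^n\setminus K_-)\longrightarrow W(X),\qquad X=\B\otimes\B^K .
\]
By \eqref{equ:points} it is adjoint to a map $R(X)\to C^*(Y)$. Both algebras have cohomology only in degrees $0$ and $m$.

The composite $Y\to W(X)\to W(\B)$ forgets the disks $K$. It is a bijection on components, by the case of arity one. So $R(X)\to C^*(Y)$ is an isomorphism on $H^0$, by Lemma \ref{lem:cohomology}.

The composite $Y\to W(X)\to W(U\otimes\B^K)=\R^n\setminus K$ is induced by $\B\otimes\B\to\bar Z\to\B$, that is, by composition with a point of $\op O(2)$. It pulls each class $\omega_{0j}$, $j\in K_\pm$, back to the class of the same name on $\R^n\setminus K_\pm$, and to zero on the other component. So $R(X)\to C^*(Y)$ is an isomorphism on $H^m$, again by Lemma \ref{lem:cohomology}.

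Thus $R(X)\simeq C^*(Y)$. Both components of $Y$ are simply connected and of finite type. By Theorem \ref{thm:binomial} and the remark following it, $Y\simeq\Map(C^*(Y),\Z)\simeq W(X)$. This completes the induction.
\hfill\qed

\end{document}
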